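\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\FF}{\mathbb F}\newcommand{\QQ}{\mathbb Q}\newcommand{\BB}{\mathbb B}
\newcommand{\VV}{\mathbb V}\newcommand{\WW}{\mathbb W}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sH}{\mathsf H}\newcommand{\sN}{\mathsf N}
\newcommand{\bE}{\mathbf E}\newcommand{\bb}{\mathbf b}\newcommand{\bs}{\mathbf s}
\newcommand{\lh}{\overleftarrow{h}}\newcommand{\rh}{\overrightarrow{h}}
\newcommand{\ul}{\underline{\lambda}}\newcommand{\scn}{\mathrm{sc}}
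\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PD}{PD}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Lie}{Lie}

\title{Arithmetic volume of parahoric Shtukas and Artin conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the arithmetic volume of the moduli stack of Shtukas for every semisimple group over a global function field, every parahoric model, and all coweights. The formulas of Feng--Yun--Zhang and Wang--Wei require good reduction at every place. In general, the volume is a higher derivative of a product of completed Artin $L$-functions and finitely many local factors, which we express through Demazure operators. There is no restriction on the characteristic, and wild ramification is accounted for by the Artin conductor.
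\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Arithmetic intersection numbers on Shimura varieties receive contributions from the primes of bad reduction. In Colmez's conjecture \cite{Col}, each logarithmic derivative of an Artin $L$-function comes with an Artin conductor. In the arithmetic volume of a Shimura curve \cite{KRY}, each prime $p$ dividing the discriminant contributes a term $\frac14\frac{p+1}{p-1}\log p$.

Over function fields, Feng, Yun and Zhang \cite{FYZ} defined the arithmetic volume of a moduli stack of Shtukas. They expressed it through higher derivatives of $L$-functions when the group scheme is reductive over the whole curve and the coweights are minuscule. Wang and Wei \cite{WW} allowed all coweights for a constant split semisimple group, and described the constants of the formula, called eigenweights, in terms of the dual group. Further computations of eigenweights appear in \cite{Feng, AW}. All these works assume good reduction everywhere. This excludes Iwahori level, division algebras and ramified unitary groups, and neither conductors nor local terms can occur.

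In this article we prove the volume formula for an arbitrary semisimple group and an arbitrary parahoric model. The legs move over the whole curve, including the bad places.

\subsection{Main result}

\subsubsection{Moduli stack of Shtukas}
Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, with function field $F$, and put $\Gal=\Gal(F^{\mathrm{sep}}/F)$. Let $G$ be a connected semisimple group over $F$. Let $\cG$ be a \emph{parahoric model} of $G$, that is, a smooth affine group scheme over $C$ with generic fiber $G$ whose restriction to every completed local ring is parahoric.

For a dominant coweight $\lambda$ of $G_{F^{\mathrm{sep}}}$, let $C_\lambda$ be the normalization of $C$ in the field of definition of the conjugacy class of $\lambda$, and put $d_\lambda=\langle2\rho,\lambda\rangle$. Consider modifications $\cP_1\dashrightarrow\cP_2$ of $\cG$-torsors with a leg in $C_\lambda$. Let $\Hk_{\cG,\le\lambda}$ be the reduced closure of the locus where the leg is generic and $\cP_1$ has position $\lambda$ relative to $\cP_2$. The maps
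\[
\lh,\rh:\Hk_{\cG,\le\lambda}\to\Bun_\cG
\]
recording $\cP_1$ and $\cP_2$ are flat and proper of relative dimension $d_\lambda+1$. Their fibers are global Schubert varieties \cite{Ric}.

For $\ul=(\lambda_1,\dots,\lambda_r)$, the stack $\Sht_{\cG,\le\ul}$ classifies chains $\cP_0\dashrightarrow\cdots\dashrightarrow\cP_r$ with $i$-th step in $\Hk_{\cG,\le\lambda_i}$, together with an isomorphism $\cP_0\cong\Frob(\cP_r)$. We call $\ul$ \emph{admissible} if $\sum_i\lambda_i$ vanishes in the group of coinvariants $\pi_1(G)_{\Gal}$.

\subsubsection{Arithmetic volume of the moduli of Shtukas}
At parahoric level the determinant line bundle depends on a weight. For each closed point $x$, choose a rational point $\chi_x$ of the Bruhat--Tits building whose parahoric is that of $\cG$, for instance the barycenter of the facet. In \S\ref{sec:cover} we attach to $\chi=(\chi_x)$ a determinant class $\theta_\chi\in H^2(\Bun_\cG)$. Define
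\begin{equation}\label{eq:Gamma}
c=\lh^*\theta_\chi-\rh^*\theta_\chi,\qquad
\Gamma_\lambda(a)=\rh_*\big(c^{d_\lambda+1}\,\lh^*a\cap[\Hk_{\cG,\le\lambda}]\big)
\quad\text{for }a\in H^*(\Bun_\cG).
\end{equation}
The \emph{arithmetic volume} is
\begin{equation}\label{eq:vol}
\vol(\Sht_{\cG,\le\ul},\chi)=q^{\dim\Bun_\cG}\tr\big(\Gamma_{\lambda_r}\cdots\Gamma_{\lambda_1}\Frob^{-1},\,H^*(\Bun_\cG)\big).
\end{equation}
The trace is the alternating sum over cohomological degrees, and we will see that it converges absolutely. Poincar\'e duality turns \eqref{eq:vol} into the trace on $H^*_c(\Bun_\cG)$ used in \cite{FYZ,WW}. If $\cG$ is constant and split, then $c=c_1(\cL_{\det})$ and \eqref{eq:vol} is the volume in \cite[\S1.2]{WW}.

\subsubsection{Main result: same modification type}
Let $\VV$ be the Gross motive of $G$. Let $E_\lambda\in\End(\VV)$ be the graded operator of \cite{WW} whose eigenvalues are the eigenweights of $\lambda$ (see \S\ref{sec:good}). It depends only on $\lambda$ and the absolute root system. The operator
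\[
\bE_\lambda=\sum_{\lambda'\in\Gal\cdot\lambda}E_{\lambda'}
\]
commutes with $\Gal$. Decompose $\VV=\bigoplus_j\rho_j(-d_j)$ according to the degree $2d_j$ and the generalized eigenvalue $\epsilon_{\lambda,j}$ of $\bE_\lambda$. The $\rho_j$ are Artin representations. Put
\begin{equation}\label{eq:b}
n(\rho_j)=(2g-2)\dim\rho_j+\deg\mathfrak f(\rho_j),\qquad
\bb_\lambda=\frac12\sum_j\epsilon_{\lambda,j}\,n(\rho_j),
\end{equation}
where $\mathfrak f$ is the Artin conductor. Thus $q^{n(\rho_j)s/2}L(s,\rho_j)$ is the completed Artin $L$-function.

For a closed point $x$, let $\sH_x$ be the quotient of $H^*(\BB\cG_x)$ by the ideal generated by the characteristic classes of $G$ of positive degree. For example, if $G$ is split and the parahoric at $x$ is the preimage of a parabolic subgroup $P$, then $\sH_x=H^*(G/P)$. In \S\ref{sec:bad} we define an explicit graded endomorphism $B_{x,\lambda}$ of this finite-dimensional space.

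\begin{thm}\label{thm:same}
Let $\ul=(\lambda,\dots,\lambda)$ be admissible of length $r$. Then
\begin{multline*}
\vol(\Sht_{\cG,\le\ul},\chi)=|\pi_1(G)_{\Gal}|\,q^{\dim\Bun_\cG}(\log q)^{-r}\\
\times\Big(\frac d{ds}\Big)^r\Big|_{s=0}
\Big(\prod_jq^{n(\rho_j)\epsilon_{\lambda,j}s/2}L(\epsilon_{\lambda,j}s+d_j,\rho_j)\prod_{x\in|C|}Z_x(s)\Big),
\end{multline*}
where $Z_x(s)=\tr\big(q_x^{sB_{x,\lambda}}\Frob_x^{-1},\sH_x\big)$ and $q_x=q^{\deg x}$. One has $Z_x=1$ whenever $\chi_x$ is a special vertex over the maximal unramified extension of $F_x$, and in particular wherever $\cG$ is reductive.
\end{thm}

\begin{remark}
For constant split $\cG$ this is the formula of \cite[\S1.2.3]{WW}, with the constant $(2g-2)b_\lambda$ there evaluated as $(g-1)\sum_i\epsilon_{\lambda,i}$, the eigenweights being counted with multiplicity. The identity $b_\lambda=\frac12\sum_i\epsilon_{\lambda,i}$ is due to Aricioglu and Wang \cite{AW} and is announced in \cite{WW}. We do not use it. Theorem \ref{thm:conductor} extends it to ramified groups.
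\end{remark}

\subsubsection{Main result: different modification types}
For $\bs=(s_1,\dots,s_r)$ near $0$, put
\begin{align*}
U(\bs)&=q^{-s_r\bE_{\lambda_r}}\cdots q^{-s_1\bE_{\lambda_1}},\qquad
\mathscr L(\bs)=\prod_{x\in|C|}\det\big(1-U(\bs)^{\deg x}\Frob_x^{-1},\VV^{I_x}\big)^{-1},\\
Z_x(\bs)&=\tr\big((q^{s_rB_{x,\lambda_r}}\cdots q^{s_1B_{x,\lambda_1}})^{\deg x}\Frob_x^{-1},\sH_x\big),
\end{align*}
where $I_x$ is the inertia group.

\begin{thm}\label{thm:main}
If $\ul$ is not admissible, the volume is zero. If $\ul$ is admissible, then
\[
\vol(\Sht_{\cG,\le\ul},\chi)=\frac{|\pi_1(G)_{\Gal}|\,q^{\dim\Bun_\cG}}{(\log q)^{r}}\,
\partial_{s_1}\cdots\partial_{s_r}\Big|_{\bs=0}\Big(q^{\sum_i\bb_{\lambda_i}s_i}\,\mathscr L(\bs)\prod_{x\in|C|}Z_x(\bs)\Big).
\]
\end{thm}

If all $\lambda_i$ are equal, the function being differentiated depends only on $s=\sum_is_i$. Theorem \ref{thm:same} is therefore a special case. Theorem \ref{thm:main} is proved in \S\ref{sec:graded}.

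\subsection{New ingredients}
We follow the plan of \cite{FYZ,WW}, which is to compute $\Gamma_\lambda$ on an associated graded of $H^*(\Bun_\cG)$. We use the Ran filtration of \cite{FYZ}, the commutator relation of \cite{WW}, and the product formula of Gaitsgory and Lurie \cite{GL,Gai}. Bad reduction calls for three further arguments.

First, we map $\Bun_\cG$ to the stack of bundles for a split group on a ramified cover of $C$. This gives generators of $H^*(\Bun_\cG)$ to which the relation of \cite{WW} applies. We never need to recover a $\cG$-torsor from its image, so the cover may be wild.

Second, the commutator of $\Gamma_\lambda$ with a divisor class attached to a bad place is supported on the special fiber of the local model. Computing it yields the operators $B_{x,\lambda}$.

Third, one must find the constant $\Gamma_\lambda(1)$, which is the degree of a global Schubert variety with degenerate fibers. We regard $\Gamma_\lambda$ as a differential operator and compare its formal adjoint with the transposed correspondence. This expresses the degree as an Euler characteristic, and so produces the Artin conductor.

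\subsection{Notations}
Put $\FF=\overline{\FF}_q$, $\overline C=C_\FF$ and $K=F\FF$. For $x\in C(\FF)$, let $O_x\subset K_x$ be the completed local ring and its fraction field. By the theorem of Steinberg and Borel--Springer, connected reductive groups over $K$ are quasi-split and have trivial $H^1$.

Cohomology is geometric, with coefficients in $k=\overline{\QQ}_\ell\cong\mathbb C$. We omit Tate twists where they play no role. $\Frob$ is the geometric Frobenius, and $L(s,\rho)=\prod_x\det(1-q_x^{-s}\Frob_x^{-1},\rho^{I_x})^{-1}$. Traces and symmetric algebras of graded spaces obey the Koszul sign rule.

Let $H$ be the pinned split adjoint group with the root system of $G$, and $W$ its Weyl group. The group $\Gal$ acts on $H$ by pinned automorphisms. Write $R^W=H^*(\BB H)$ and $\VV=R^W_+/(R^W_+)^2$. We fix a graded $\Gal$-equivariant splitting $\VV\subset R^W_+$. The basic form on coweights is $(v,v')=\sum_\alpha\alpha(v)\alpha(v')/2h^\vee_\alpha$, where $\alpha$ runs over all roots and $h_\alpha^\vee$ is the dual Coxeter number of the simple factor containing $\alpha$. A loop $\gamma$ defines the modification $\cP_1$ of the trivial torsor $\cP_2$ that has $\gamma$ as a local section.

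\section{General formalism}

In this section we construct the class $\theta_\chi$ and the operators that appear in Theorem \ref{thm:main}. Unless Frobenius is mentioned, we work over $\FF$, and $\cG$ may be any parahoric model over $\overline C$.

\subsection{Weights and the determinant class}\label{sec:cover}
A \emph{weight} for $\cG$ is a family $\chi=(\chi_x)_{x\in C(\FF)}$, where $\chi_x$ is a rational point in the closure of the facet of $\cG$ in the building of $G_{K_x}$. We say that $\cG$ is \emph{special} if all these facets are special vertices. A special model has a unique weight.

\subsubsection{A splitting cover}
Choose a connected Galois cover $p:Y\to\overline C$, with group $\Sigma$, such that $K(Y)$ is Galois over $F$, splits $G$, and makes every $\chi_x$ hyperspecial. The last condition holds once the ramification indices at finitely many points are sufficiently divisible. We always take $Y$ large enough for the finitely many weights under discussion.

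Let $\Omega\subset C(\FF)$ be a nonempty finite Frobenius-stable set containing the branch points of $p$ and the points where $\cG$ is not reductive. Put $Y^\circ=Y\setminus p^{-1}(\Omega)$, and let $\xi\in H^2(Y)$ be the class of a point.

The weight defines a semisimple group scheme $\widetilde\cG_\chi$ over $Y$. Since $\cG(O_x)$ fixes $\chi_x$, the extension principle \cite[1.7]{BT} gives a homomorphism $\cG_Y\to\widetilde\cG_\chi$. The adjoint group of $\widetilde\cG_\chi$ is an inner form of $H$. Hence a $\cG$-torsor $\cP$ induces an $H$-torsor $\cP_\chi$ on $Y$, and we obtain $\Sigma$-equivariant maps
\[
\ev:\Bun_\cG\times Y\to\BB\cG_Y\to\BB H.
\]
For $\alpha\in R^W$ and $z\in H_\bullet(Y)$ of degree $|z|$, put $\alpha^z=\int_z\ev^*\alpha\in H^*(\Bun_\cG)$. Then $(\sigma\alpha)^{\sigma z}=\alpha^z$ for $\sigma\in\Sigma$.

Let $H_i$ be the simple factors of $H$. We define
\begin{equation}\label{eq:theta}
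\theta_\chi=-\frac1{|\Sigma|}\sum_i\frac1{2h_i^\vee}\,c_1\big(\det R\Gamma(Y,\cP_\chi\times^H\Lie H_i)\big).
\end{equation}
By Grothendieck--Riemann--Roch, each first Chern class here is the integral of $\mathrm{ch}_2$ over $Y$. So $\theta_\chi$ does not change when $Y$ is enlarged.

\subsubsection{Classes at a point}\label{sec:point}
Fix $x\in C(\FF)$. Choose an alcove whose closure contains the facet of $\cG$, and an apartment $\mathcal A$ containing it. Let $S\subset G_{K_x}$ be the corresponding maximal split torus and $T$ its centralizer, and choose a Borel subgroup over $K_x$ containing $T$. Put $V_x=X_*(S)_\QQ$, and let $W_0=W^{I_x}$ be the relative Weyl group.

Let $\cI$ be the Iwahori group scheme of the alcove. We identify
\[
R_x:=\Sym(V_x\otimes k)\cong H^*(\BB\cI_x)
\]
by sending $v\in V_x$ to the first Chern class of the rational character $-(v,\cdot)$ of $S$. Then $H^*(\BB\cG_x)=R_x^{W_x}$, where $W_x\subset W_0$ is the Weyl group of the facet. Classes on $\BB\cG_x$ and their pullbacks to $\Bun_\cG$ are denoted by the same letters.

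\begin{lemma}\label{lem:point}
\begin{enumerate}
\item The map $R^W\to R_x$ given by a point of $Y$ over $x$ induces an isomorphism $\Sym(\VV_{I_x})\cong R_x^{W_0}$.
\item Suppose $\cG$ is Iwahori at $x$, and let $\chi,\chi'$ be weights that agree away from $x$. Then $\theta_{\chi'}-\theta_\chi$ is the class $\chi'_x-\chi_x\in V_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map is restriction of polynomials from $\mathfrak t=X_*(T)\otimes k$ to $\mathfrak t^{I_x}$. The splitting identifies $\mathfrak t/W$ with $\VV^*$ equivariantly. The quotient map is finite, and it is \'etale at the regular $I_x$-fixed point $\rho^\vee$. So $\mathfrak t^{I_x}\to(\VV^*)^{I_x}$ is a finite map between affine spaces of the same dimension. If two regular points of $\mathfrak t^{I_x}$ are $W$-conjugate, the conjugating element is unique and hence lies in $W_0$. Thus $\mathfrak t^{I_x}/W_0\to(\VV^*)^{I_x}$ is finite and birational, and therefore an isomorphism.

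(2) Put $v=\chi'_x-\chi_x$, and let $e_x$ be the ramification index. At a point of $Y$ over $x$, the Lie algebra lattices of $\chi'$ and $\chi$ have the same toral part. In the root space of $\alpha$, the first has length $e_x\alpha(v)$ relative to the second. So $L^+\cI$ acts on their relative determinant by a character whose restriction to $S$, normalized as in \eqref{eq:theta}, is $e_x(v,\cdot)$. Sum over the $|\Sigma|/e_x$ points over $x$ and multiply by $-1/|\Sigma|$.
\end{proof}

Let $\overline R_x$ be the coinvariant algebra of $W_0$ on $R_x$. By Lemma \ref{lem:point}(1),
\[
\sH_x:=H^*(\BB\cG_x)\otimes_{R^W}k=\overline R_x^{W_x}.
\]

\subsection{Global relative Hecke operators}
Let $\cH_\lambda$ be the base change of $\Hk_{\cG,\le\lambda}$ along $Y\to C_\lambda$, with leg $l:\cH_\lambda\to Y$. For $a\in H^*(\Bun_\cG)$ and $b\in H^*(\cH_\lambda)$, write
\[
\delta(a)=\lh^*a-\rh^*a,\qquad \int b=\rh_*(b\cap[\cH_\lambda]),\qquad
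\gamma_\lambda(a)=\frac1{|\Sigma|}\int c^{d_\lambda+1}\,\lh^*a.
\]
The curve $C_\lambda\otimes\FF$ is the disjoint union of the curves $Y/\mathrm{Stab}_\Sigma(\lambda')$, where $\lambda'$ runs over representatives of the $\Sigma$-orbits in $\Gal\cdot\lambda$. Since $\gamma_{\sigma\lambda'}=\gamma_{\lambda'}$ for $\sigma\in\Sigma$, we get
\begin{equation}\label{eq:orbit}
\Gamma_\lambda=\sum_{\lambda'\in\Gal\cdot\lambda}\gamma_{\lambda'}.
\end{equation}

\begin{lemma}\label{lem:level}
Let $\cI\to\cG$ be the model that is Iwahori at the points of $\Omega$, for alcoves chosen as in \S\ref{sec:point}. Give both models the weight $\chi$. Then pullback from $\Bun_\cG$ to $\Bun_\cI$ commutes with $\gamma_\lambda$.
\end{lemma}

\begin{proof}
The stack $\cH_\lambda$ for $\cI$ maps to the base change, along $\rh$, of the stack $\cH_\lambda$ for $\cG$. This map is proper and is an isomorphism over $Y^\circ$, so it preserves fundamental classes. Apply the projection formula and smooth base change.
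\end{proof}

\subsection{Local relative Hecke operators}

\subsubsection{The operator on the Gross motive}\label{sec:good}
We recall some definitions from \cite[\S\S2.3, 4.1]{WW}. The local Hecke stack $\Hk_H^{\mathrm{loc}}$ classifies a pointed formal disc and a modification $\mathcal E_1\dashrightarrow\mathcal E_2$ of $H$-torsors on it. It carries the first Chern class $\hbar$ of the tangent line of the disc, and a class $[\alpha]=\hbar^{-1}(\lh^*\alpha-\rh^*\alpha)$ for each $\alpha\in R^W$. Its determinant bundle $\cL_{\det}$ is the product, over the simple factors, of the relative determinants $(\mathrm{ad}\,\mathcal E_2:\mathrm{ad}\,\mathcal E_1)^{1/2h^\vee}$. The $L^+H$-equivariant integral
\[
\nabla_\lambda\alpha=\int_{\Gr_{H,\le\lambda}}c_1(\cL_{\det})^{d_\lambda+1}[\alpha]
\]
is a degree-preserving derivation of $R^W$. The map it induces on $\VV$ is by definition $-E_\lambda$. By transport of structure, $\nabla_{\sigma\lambda}=\sigma\nabla_\lambda\sigma^{-1}$ for $\sigma\in\Gal$.

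\subsubsection{The operators at bad places}\label{sec:bad}
Keep the notation of \S\ref{sec:point}. Realize the rational apartment as an affine hyperplane, parallel to $V_x$, in a vector space $\widehat V_x\supset V_x$ of dimension $\dim V_x+1$. The Iwahori--Weyl group $\widetilde W$ acts on $\widehat R_x=\Sym(\widehat V_x\otimes k)=R_x[\chi_x]$. For $\mu\in X_*(T)_{I_x}$, let $t^\mu\in\widetilde W$ be the class of an element of $T(K_x)$ with Kottwitz invariant $\mu$. It translates $\mathcal A$ by $-\mu$.

Let $s$ be the reflection in a wall of the alcove. The reductive quotient of the corresponding parahoric has two roots. Let $a_s$ be the one that increases from the wall into the alcove, regarded as an element of $V_x$ by means of the basic form. As in \cite{KK}, put $\partial_s=a_s^{-1}(1-s)$. Put $\partial_w=\partial_{s_1}\cdots\partial_{s_n}\tau$ for a reduced expression $w=s_1\cdots s_n\tau$ with $\tau$ of length zero. Let
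\[
\partial_w^{(m)}=[\cdots[[\partial_w,\chi_x],\chi_x],\dots,\chi_x]\in\End(\widehat R_x)
\]
be the $m$-fold commutator with multiplication by $\chi_x$. If $\partial_w=\sum_{w'}f_{w'}w'$ with $f_{w'}\in\mathrm{Frac}(R_x)$, then $\partial_w^{(m)}=\sum_{w'} f_{w'}(w'\chi_x-\chi_x)^mw'$. So $\partial^{(m)}_w$ preserves $R_x$ and is $R_x^{W_0}$-linear, and it acts on $\overline R_x$.

For $v\in V_x$, define
\begin{equation}\label{eq:D}
D^{(m)}_{\lambda,\chi_x}(v)=\sum_{\lambda'\in\Gal\cdot\lambda}\ \sum_{\mu\in W_0\overline{\lambda'}}(v,\mu)\,\partial^{(m)}_{t^\mu},
\end{equation}
where $\overline{\lambda'}$ is the image in $X_*(T)_{I_x}$ of the dominant coweight $\lambda'$. Each $t^\mu$ here has length $d_\lambda$, so \eqref{eq:D} has polynomial degree $m-d_\lambda$. Choose a special vertex $o_x$ of the alcove, put $\chi_x(t)=o_x+t(\chi_x-o_x)$, and define the rational number
\begin{equation}\label{eq:beta}
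\beta_{x,\lambda}=(d_\lambda+1)\int_0^1D^{(d_\lambda)}_{\lambda,\chi_x(t)}(\chi_x-o_x)(1)\,dt.
\end{equation}

\begin{prop}\label{prop:B}
There is a unique endomorphism $B_{x,\lambda}$ of $\overline R_x$ such that
\begin{equation}\label{eq:B}
B_{x,\lambda}(1)=\beta_{x,\lambda},\qquad[B_{x,\lambda},v]=D^{(d_\lambda+1)}_{\lambda,\chi_x}(v)\quad\text{for all }v\in V_x.
\end{equation}
It preserves $\sH_x$, and its restriction to $\sH_x$ depends only on $\cG$, $\chi_x$ and $\lambda$.
\end{prop}

The equations \eqref{eq:B} compute $B_{x,\lambda}$ recursively on monomials, which gives uniqueness. The remaining assertions are proved in \S\ref{sec:graded}. If the facet of $\cG$ at $x$ is a special vertex, then $\sH_x=k$, and the choice $o_x=\chi_x$ shows that $B_{x,\lambda}$ vanishes on $\sH_x$. For a closed point $x$, as in the introduction, we use any geometric point over it.

\section{Calculating global relative Hecke operators}

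In this section we prove Theorem \ref{thm:main}, apart from the evaluation of one constant, which is the subject of \S\ref{sec:conductor}.

\subsection{Cohomology of \texorpdfstring{$\Bun_\cG$}{BunG}}
Put
\[
\WW=(\VV\otimes H_\bullet(Y))_\Sigma,\qquad A=\Sym(\WW),
\]
where $\alpha\otimes z$ has cohomological degree $\deg\alpha-|z|\ge2$. Let $A_+$ be the augmentation ideal. By Lemma \ref{lem:point}(1), the class of a point of $Y$ gives a map $R_x^{W_0}\to A$ for each $x$. Define
\[
\cT=A\otimes_{\bigotimes_{x\in\Omega}R_x^{W_0}}\bigotimes_{x\in\Omega}R_x^{W_x}.
\]
This is a finite free $A$-module with $\cT/A_+\cT=\bigotimes_{x\in\Omega}\sH_x$. The classes $\alpha^z$ and the classes at the points of $\Omega$ define a ring homomorphism $\cT\to H^*(\Bun_\cG)$.

\begin{thm}\label{thm:AB}
We have $\pi_0(\Bun_\cG)=\pi_1(G)_\Sigma$, and $\cH_\lambda$ translates components by the class of $\lambda$. For every component $\Bun_\cG^\nu$, the map $\cT\to H^*(\Bun_\cG^\nu)$ is an isomorphism.
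\end{thm}

The description of $\pi_0$ is due to Heinloth \cite{Hei}. For reductive group schemes, the isomorphism is the Atiyah--Bott formula of \cite{HS,GL,FYZ}. We prove Theorem \ref{thm:AB} in \S\ref{sec:ABproof}. Until then we regard $\cT$ as a subring of $H^*(\Bun_\cG)=k^{\pi_0(\Bun_\cG)}\otimes\cT$.

Give $\alpha\otimes z$ \emph{Ran degree} $|z|$, and give $R_x^{W_x}$ Ran degree $0$. This defines a grading $\cT=\bigoplus_n\cT_n$ and the \emph{Ran filtration} $\cT_{\le n}$, as in \cite{FYZ}. By the K\"unneth formula, $(\alpha\alpha')^z$ is a linear combination of products $\alpha^{z_1}\alpha'^{z_2}$ with $|z_1|+|z_2|=|z|$. So for every $\alpha\in R^W$, the class $\alpha^z$ lies in $A$ and has Ran degree $|z|$. It lies in $A_+^2$ if $\alpha\in(R^W_+)^2$.

\subsection{Commutator relations}

\subsubsection{The classes $\alpha^z$}\label{sec:horizontal}
We use the following result of Wang and Wei \cite[Theorem 3.2 and its corollary]{WW}; another proof is given in \cite{Liu}. On the Hecke stack of $H$-torsors over $Y$, with leg $l$, one has
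\begin{equation}\label{eq:WW}
\lh^*\alpha^z-\rh^*\alpha^z=[\alpha]\cup l^*\PD(z)\qquad(\alpha\in R^W,\ z\in H_\bullet(Y)).
\end{equation}
Here $\PD(z)\in H^{2-|z|}(Y)$ is defined by $\int_Y\zeta\cup\PD(z)=\int_z\zeta$.

A point of $\cH_\lambda$ with leg $y$ gives a modification from $\cP_{1,\chi}$ to $\cP_{2,\chi}$ along the divisor $\sum_{\sigma\in\Sigma}\sigma y$. Order $\Sigma$. Consider factorizations of this modification into a chain whose step indexed by $\sigma$ has leg $\sigma y$ and is bounded by $\sigma\lambda$. They form a stack that is representable and proper over $\cH_\lambda$, and over $Y^\circ$ the factorization exists and is unique. Let $\cH'_\lambda$ be the closure of the part over $Y^\circ$. The map $\cH'_\lambda\to\cH_\lambda$ is proper and birational, so we may compute $\int$ on $\cH'_\lambda$.

A subscript $\sigma$ will denote pullback from $\Hk_H^{\mathrm{loc}}$ along the step indexed by $\sigma$. Applying \eqref{eq:WW} and \eqref{eq:theta} to each step, we obtain on $\cH'_\lambda$
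\begin{equation}\label{eq:chain}
\delta(\alpha^z)=\sum_\sigma[\alpha]_\sigma\cup l^*\PD(\sigma^{-1}z),\qquad c=\frac1{|\Sigma|}\sum_\sigma c_1(\cL_{\det})_\sigma.
\end{equation}

This construction involves only the restrictions of the torsors to the formal disc at $p(y)$. So $(\rh,l):\cH'_\lambda\to\Bun_\cG\times Y$ is a smooth base change of a map $[J\backslash M]\to\BB J$. Here $M$ is an irreducible proper variety over $Y$, and $J$ is a jet group of $\cG$ of large finite order, pulled back to $Y$. The group $J$ is smooth over $Y$ with connected fibers, and $H^*(\BB J)=H^*(\BB\cG_Y)$. The map $(\lh,l)$ has a description of the same kind. We call a class on $\cH'_\lambda$ \emph{local} if it comes from $[J\backslash M]$. The classes $[\alpha]_\sigma$ and $c$ are local.

Over a point of $Y^\circ$, the fiber of $M$ is a Schubert variety that maps birationally onto $\Gr_{H,\le\lambda}$. Integrating a local class $b$ equivariantly over this fiber gives an element $\langle b\rangle\in R^W$.

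\begin{lemma}\label{lem:integral}
Let $b$ be a local class of even degree.
\begin{enumerate}
\item The class $\int b\cup l^*\PD(z)$ lies in $\cT$ and is congruent to $\langle b\rangle^z$ modulo $\cT_{<|z|}$.
\item For $\zeta\in H^j(Y)$, the class $\int b\cup l^*\zeta\cup\prod_{i=1}^m\delta(\alpha_i^{z_i})$ lies in $\cT_{\le n}$, where $n=\sum_i|z_i|+2-2m-j$.
\item We have $\int c^{d_\lambda+1}\delta(\alpha^z)\equiv\sum_{\sigma\in\Sigma}(\nabla_{\sigma\lambda}\alpha)^z$ modulo $\cT_{<|z|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pushforward of $b$ is an even class on the smooth stack $\BB\cG_Y$. Since $Y^\circ$ is a connected affine curve, the even cohomology of $\BB\cG_{Y^\circ}$ is $R^W$. By the Gysin sequence, the pushforward is the sum of $\langle b\rangle$ and of classes pushed forward from the fibers $\BB\cG_{p(y)}$, $y\in p^{-1}(\Omega)$. Its pullback to $\Bun_\cG\times Y$ is therefore $\ev^*\langle b\rangle+f\otimes\xi$ with $f\in\cT_0$. Now integrate over $z$. The second term contributes only when $|z|=2$.

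(2) By \eqref{eq:chain}, the integrand is a sum of products of an even local class with a class on $Y$ of degree $j+\sum_i(2-|z_i|)$. Apply (1).

(3) Over $Y^\circ$, the step indexed by $\sigma$ is the $\sigma$-conjugate of the step indexed by $1$. So $[\alpha]_\sigma=[\sigma^{-1}\alpha]_1$ and $c=c_1(\cL_{\det})_1$ there. By (1), the term indexed by $\sigma$ in \eqref{eq:chain} contributes $(\nabla_\lambda\sigma^{-1}\alpha)^{\sigma^{-1}z}=(\nabla_{\sigma\lambda}\alpha)^z$.
\end{proof}

\subsubsection{The classes at a point}
Assume that $\cG$ is Iwahori at $x\in\Omega$. For $w\in\widetilde W$, let $\cH_{x,w}$ be the reduced stack of modifications at $x$ with relative position $\le w$. Put
\[
\Gamma_w^{(m)}(a)=\rh_*\big(c^m\,\lh^*a\cap[\cH_{x,w}]\big).
\]
Extend the map $R_x\to H^*(\Bun_\cG)$ to $\widehat R_x$ by sending $\chi_x$ to $\theta_\chi$. For $y\in p^{-1}(x)$, the type of the modifications in $\cH_\lambda$ near $y$ is a dominant coweight $\lambda_y$ of $T$, defined up to $I_x$. When $\lambda$ runs through a Galois orbit, $\lambda_y$ runs through the same orbit.

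\begin{prop}\label{prop:vertical}
\begin{enumerate}
\item The map $\widehat R_x\to H^*(\Bun_\cG)$ intertwines $\partial_w^{(m)}$ with $\Gamma_w^{(m)}$.
\item Let $f\in R_x$, let $f'$ be a product of classes at other points of $\Omega$, and let $a\in A$ have Ran degree $n$. Then $\Gamma_w^{(m)}(ff'a)\in\partial_w^{(m)}(f)f'a+\cT_{<n}$.
\item For $v\in V_x$, the following holds in the Borel--Moore homology of $\cH_\lambda$:
\[
\delta(v)\cap[\cH_\lambda]=e_x\sum_{y\in p^{-1}(x)}\ \sum_{\mu\in W_0\overline{\lambda_y}}(v,\mu)\,[\cH_{x,t^\mu}\times\{y\}].
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) The operator $\Gamma_w^{(m)}$ is the $m$-fold commutator of $\Gamma_w^{(0)}$ with $\theta_\chi$, so we may take $m=0$. Demazure resolutions are birational, so it suffices to treat elements of length zero and simple reflections. By Lemma \ref{lem:point}(2), every rational point $\chi'_x$ of the closed alcove maps to $\theta_{\chi'}$, where $\chi'$ agrees with $\chi$ away from $x$.

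If $\tau$ has length zero, then $\cP_{1,\chi'}\cong\cP_{2,\tau\chi'}$ on $\cH_{x,\tau}$. So $\Gamma_\tau^{(0)}$ is a ring automorphism sending $\theta_{\chi'}$ to $\theta_{\tau\chi'}$, as required.

For a simple reflection $s$, we have $\Gamma_s^{(0)}=\pi^*\pi_*$, where $\pi$ is the $\mathbb P^1$-bundle that enlarges the Iwahori to the parahoric of the wall. Its relative tangent class is $a_s$. The ring $\widehat R_x^s$ is generated by $a_s^2$ and by the rational points of the closed alcove that lie on the wall. All these classes are pulled back along $\pi$. Since $\widehat R_x=\widehat R_x^s\oplus a_s\widehat R_x^s$, the claim follows from $\pi_*1=0$ and $\pi_*a_s=2$.

(2) On $\cH_{x,w}$ we have $\delta(f')=0$. Apply \eqref{eq:WW} with constant legs at the points of $p^{-1}(x)$. It shows that $\delta(\alpha^z)=0$ for $|z|\le1$, and that $\delta(\alpha^z)$ is pulled back from $L^+\cI\backslash LG/L^+\cI$ for $|z|=2$. The classes $c$ and $\lh^*f$ are pulled back from this stack as well, and the integral of any such class lies in $R_x$. Expand $\lh^*a$ by writing $\lh^*=\rh^*+\delta$ on each generator. Every term containing a factor $\delta(\alpha^z)$ contributes to $\cT_{<n}$, and the remaining term is given by (1).

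(3) We use \cite[Theorem 6.12]{HR}, which holds for all reductive groups in equal characteristic. It states that the special fiber of a global Schubert variety is generically reduced, and that its reduction is the admissible locus. Thus the fiber of $\cH_\lambda$ over $y$ is generically reduced, with irreducible components those of the stacks $\cH_{x,t^\mu}$, $\mu\in W_0\overline{\lambda_y}$.

After scaling $v$, we may assume that $\eta=-(v,\cdot)$ is the restriction of a character of $T$. Let $\cL_\eta$ be the associated line bundle on $\Bun_\cG$. The bundle $\lh^*\cL_\eta\otimes\rh^*\cL_\eta^{-1}$ has first Chern class $\delta(v)$, and it is canonically trivial where the leg is not over $x$. We must show that the resulting rational section has order $e_x(v,\mu)$ along $\cH_{x,t^\mu}\times\{y\}$.

This order depends only on the formal disc at $x$. So we may compute it on the fiber of $\rh$ over the trivial torsor. That fiber is flat over $Y$. By generic reducedness and Iwahori equivariance, it is smooth over $Y$ at $t^\mu$. Hence the order can be read off on any formal section through $t^\mu$.

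Lift $\mu$ to $\dot\mu\in W_0\lambda_y$. Let $u$ be a uniformizer at $y$, let $u'$ be its value at the leg, and let $\Sigma_y$ be the stabilizer of $y$. The norm of $\dot\mu(u-u')$ is
\[
\prod_{\sigma\in\Sigma_y}(\sigma\dot\mu)\big(\sigma(u)-u'\big).
\]
It is a loop in the connected N\'eron model of $T$, and hence in $\cG$. It has type $\lambda_y$ for generic $u'$, and it specializes to $t^\mu$ at $u'=0$. It therefore defines a section of the required kind.

The value of this loop at $u=0$ gives a generator of $\lh^*\cL_\eta$ along the section. Applying $\eta$ to the value gives $(-u')^{e_x\langle\eta,\mu\rangle}$. So the canonical rational section has order $-e_x\langle\eta,\mu\rangle=e_x(v,\mu)$.
\end{proof}

\subsection{Global relative Hecke operators on the associated graded}\label{sec:graded}
The last input is the following theorem, which is proved in \S\ref{sec:conductor}.

\begin{thm}\label{thm:conductor}
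If $\cG$ is special, then $\Gamma_\lambda(1)=\bb_\lambda$. In other words, the top self-intersection of $c$ on the global Schubert variety over $C_\lambda$ is $\frac12\sum_j\epsilon_{\lambda,j}n(\rho_j)$.
\end{thm}

The associated graded of $\cT$ for the Ran filtration is $\cT$ itself. Passing next to the associated graded for the $A_+$-adic filtration gives $\Sym(\WW)\otimes\bigotimes_{x\in\Omega}\sH_x$. Let $\nabla_{\bE_\lambda}$ be the derivation of $\Sym(\WW)$ that extends the action of $\bE_\lambda\otimes\mathrm{id}$ on $\WW$.

\begin{prop}\label{prop:graded}
Each $\gamma_\lambda$ preserves $\cT$. The operator $\Gamma_\lambda$ preserves the Ran filtration and, on its associated graded, the $A_+$-adic filtration. The induced operator on $\Sym(\WW)\otimes\bigotimes_{x\in\Omega}\sH_x$ is
\[
\bb_\lambda-\nabla_{\bE_\lambda}+\sum_{x\in\Omega}B_{x,\lambda}.
\]
\end{prop}

\begin{proof}[Proof of Propositions \ref{prop:graded} and \ref{prop:B}]
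Suppose first that $\cG$ is Iwahori at every point of $\Omega$. Let $\nabla$ be the derivation of $A$ given by
\[
\nabla(\alpha^z)=\sum_{\lambda'\in\Gal\cdot\lambda}(\nabla_{\lambda'}\alpha)^z\qquad(\alpha\in\VV).
\]
It preserves the Ran degree and $A_+$, and it induces $-\bE_\lambda$ on $A_+/A_+^2=\WW$.

Let $a\in A$ be a monomial of Ran degree $n$. Expand $\lh^*a$ by writing $\lh^*=\rh^*+\delta$ on each generator. By Lemma \ref{lem:integral}(2), $\gamma_\lambda(a)\in\cT$, and the terms with two or more factors $\delta$ contribute to $\cT_{<n}$. By Lemma \ref{lem:integral}(3) and \eqref{eq:orbit},
\begin{equation}\label{eq:onA}
\Gamma_\lambda(a)\equiv\Gamma_\lambda(1)\,a+\nabla a\pmod{\cT_{<n}},\qquad\Gamma_\lambda(1)\in k.
\end{equation}

For $v\in V_x$, Proposition \ref{prop:vertical}(3) expresses $[\gamma_\lambda,v]$ as a combination of the operators $\Gamma_{t^\mu}^{(d_\lambda+1)}$. These preserve $\cT$. Since $\cT$ is generated over $A$ by the spaces $V_x$, it follows that $\gamma_\lambda$ preserves $\cT$. Summing over the Galois orbit and over the $|\Sigma|/e_x$ points $y$ gives
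\begin{equation}\label{eq:comm}
[\Gamma_\lambda,v]=\sum_{\lambda'\in\Gal\cdot\lambda}\ \sum_{\mu\in W_0\overline{\lambda'}}(v,\mu)\,\Gamma_{t^\mu}^{(d_\lambda+1)}.
\end{equation}
Let $f$ be a product of elements of the spaces $V_x$. Commute $\Gamma_\lambda$ past the factors of $f$ one at a time, using \eqref{eq:comm} and Proposition \ref{prop:vertical}(2), and then apply \eqref{eq:onA}. The result is
\[
\Gamma_\lambda(f)\in\cT_0,\qquad\Gamma_\lambda(fa)\equiv\Gamma_\lambda(f)\,a+f\,\nabla a\pmod{\cT_{<n}}.
\]
This proves the statements about filtrations. The induced operator is $-\nabla_{\bE_\lambda}\otimes1+1\otimes\overline\Gamma$, where $\overline\Gamma$ acts on $\bigotimes_x\overline R_x$ and satisfies
\[
\overline\Gamma(1)=\Gamma_\lambda(1),\qquad[\overline\Gamma,v]=D^{(d_\lambda+1)}_{\lambda,\chi_x}(v)\quad(v\in V_x).
\]
The last operator acts only on the factor $\overline R_x$. So $\overline\Gamma-\Gamma_\lambda(1)$ preserves each subring $\overline R_x$. Define $B_{x,\lambda}$ to be its restriction plus $\beta_{x,\lambda}$. Then \eqref{eq:B} holds, and
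\[
\overline\Gamma=\Gamma_\lambda(1)+\sum_x(B_{x,\lambda}-\beta_{x,\lambda}),
\]
because both sides have the same value at $1$ and the same commutators with all $v$.

It remains to find $\Gamma_\lambda(1)$. By Lemma \ref{lem:point}(2) it is a polynomial function of $\chi$. By Proposition \ref{prop:vertical}(1) and (3), its derivative in the direction $v\in V_x$ is $(d_\lambda+1)D^{(d_\lambda)}_{\lambda,\chi_x}(v)(1)$, which depends only on $\chi_x$. At the weight $o=(o_x)$ its value is $\bb_\lambda$, by Lemma \ref{lem:level} and Theorem \ref{thm:conductor}. Integrating from $o$ to $\chi$ gives
\begin{equation}\label{eq:constant}
\Gamma_\lambda(1)=\bb_\lambda+\sum_{x\in\Omega}\beta_{x,\lambda}.
\end{equation}
This completes the Iwahori case.

For general $\cG$, take $\cI\to\cG$ as in Lemma \ref{lem:level}. The ring $\cT$ for $\cG$ is the ring of $\prod_xW_x$-invariants in the ring $\cT$ for $\cI$. It is therefore a direct summand as a Ran-graded $A$-module. By Theorem \ref{thm:AB}, it is also the intersection of the latter ring with $H^*(\Bun_\cG)$. So Proposition \ref{prop:graded} follows by restriction, and $B_{x,\lambda}$ preserves $\sH_x$.

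Finally, $B_{x,\lambda}-\beta_{x,\lambda}$ on $\sH_x$ is induced by $\Gamma_\lambda-\Gamma_\lambda(1)$, which involves no auxiliary choice. The choices at distinct points of $\Omega$ can be varied independently, so \eqref{eq:constant} shows that no $\beta_{x,\lambda}$ depends on them. Any given $x$ can be added to $\Omega$, and Proposition \ref{prop:B} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Now $\cG$ and $\chi$ are defined over $\FF_q$. Frobenius then preserves $\cT$, the subring $A$ and the Ran grading. By Proposition \ref{prop:B}, it carries the operator $B_{x,\lambda}$ on $\sH_x$ to the operator at the conjugate point.

Expand $\Gamma_{\lambda_r}\cdots\Gamma_{\lambda_1}$ using \eqref{eq:orbit}. On $k^{\pi_0(\Bun_\cG)}\otimes\cT$, the operator $\gamma_{\lambda'}$ is the tensor product of a translation by $\lambda'$ with $\gamma_{\lambda'}|_\cT$. Consider $\Frob^{-1}$ composed with the translation by $\sum_i\lambda'_i$, acting on the finite group $\pi_1(G)_\Sigma$. It has $|\pi_1(G)_{\Gal}|$ fixed points if $\ul$ is admissible, and none otherwise. This number does not depend on the choice of the $\lambda'_i\in\Gal\cdot\lambda_i$. So it remains to compute the trace of $\Gamma_{\lambda_r}\cdots\Gamma_{\lambda_1}\Frob^{-1}$ on $\cT$.

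Fix a cohomological degree. By Proposition \ref{prop:graded}, the trace in that degree is obtained by applying $(\log q)^{-r}\partial_{s_1}\cdots\partial_{s_r}|_{\bs=0}$ to the contribution of the same degree to
\begin{equation}\label{eq:generating}
q^{\sum_i\bb_{\lambda_i}s_i}\cdot\tr\big(U(\bs)\Frob^{-1},\Sym\WW\big)\cdot
\tr\Big(\bigotimes_{x\in\Omega}\big(q^{s_rB_{x,\lambda_r}}\cdots q^{s_1B_{x,\lambda_1}}\big)\circ\Frob^{-1},\bigotimes_{x\in\Omega}\sH_x\Big).
\end{equation}
The eigenvalues of $\Frob^{-1}$ on $\WW$ have absolute value at most $q^{-1}$. For $\bs$ in a small polydisc, those of $U(\bs)\Frob^{-1}$ are bounded by a constant less than $1$. So the sum over all degrees converges absolutely and uniformly there. By Cauchy's estimates, \eqref{eq:vol} converges absolutely and may be computed by differentiating the sum.

The space $\WW$ is dual to $H^\bullet(\overline C,j_*\VV^*)$, where $j$ is the inclusion of the complement of $\Omega$. Since $U(\bs)$ commutes with $\Gal$, we may use it to twist the Frobenius structure on $j_*\VV^*$. The Grothendieck trace formula for the twisted sheaf identifies the second factor of \eqref{eq:generating} with $\mathscr L(\bs)$. In the third factor, Frobenius permutes cyclically the spaces indexed by the geometric points over a given closed point $x$. The trace on their tensor product is $Z_x(\bs)$.
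\end{proof}

\subsection{Proof of Theorem \ref{thm:AB}}\label{sec:ABproof}

\subsubsection{Special models of simply connected groups}
Let $\pi:\BB\cG\to\overline C$ be the projection. Then $\mathcal B=\pi_*\pi^*\omega_{\overline C}$ is a commutative algebra for the $!$-tensor product, with $!$-fibers $R\Gamma(\BB\cG_x)$. The product formula of Gaitsgory and Lurie (\cite[\S4.1]{GL}; see \cite{Gai} for a proof) applies to every smooth affine group scheme with connected fibers and semisimple simply connected generic fiber. It states that the evaluation map
\[
\mathcal B\to R\Gamma(\Bun_\cG)\otimes\omega_{\overline C}
\]
is initial among algebra maps $\mathcal B\to\Lambda\otimes\omega_{\overline C}$, with $\Lambda$ a commutative algebra in complexes of $k$-vector spaces.

A class $\alpha\in R^W$ of degree $m$ gives a class on $\BB\cG_Y$. By adjunction it gives a map $p_*\omega_Y[-m]\to\mathcal B$. These maps induce $\mathcal N:=(\VV\otimes p_*\omega_Y)_\Sigma\to\mathcal B$, and hence an algebra map $\Sym^!(\mathcal N)\to\mathcal B$. On the $!$-fiber at $x$, this is $\Sym(\VV_{I_x})\to H^*(\BB\cG_x)$. If $\cG$ is special, it is an isomorphism for all $x$ by Lemma \ref{lem:point}(1). So $\mathcal B$ is free on $\mathcal N$, and the universal property gives
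\[
R\Gamma(\Bun_\cG)\cong\Sym R\Gamma(\overline C,\mathcal N)=\Sym(\WW),
\]
with the generators mapping to the classes $\alpha^z$. In particular $\Bun_\cG$ is connected.

\subsubsection{Special models of arbitrary semisimple groups}
All $\cG$-torsors are generically trivial, so they are described by adelic double cosets. The Kottwitz map $G(K_x)\to\pi_1(G)_{I_x}$ is surjective, and its kernel is the product of the image of $G^{\scn}(K_x)$ with $\cG(O_x)$ \cite{HRa}. The sum of the targets is $(\mathrm{Div}(Y)\otimes\pi_1(G))_\Sigma$.

Let $T$ be a maximal torus in a Borel subgroup of $G_K$. Tori over $K$ have trivial $H^1$. Hence $G(K)$ is generated by $T(K)$ and the image of $G^{\scn}(K)$, and the norm $T(K(Y))\to T(K)$ is surjective. So the image of $G(K)$ in the sum above is the image of the principal divisors. As $\Pic^0(Y)$ is divisible, we obtain a surjection
\[
\kappa:\Bun_\cG(\FF)\to(\Pic(Y)\otimes\pi_1(G))_\Sigma=\pi_1(G)_\Sigma.
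\]
A modification of type $\lambda$ with leg in $Y^\circ$ changes $\kappa$ by $\lambda$. The fiber of $\kappa$ through $\cP$ is the image of
\[
\psi_\cP:\Bun_{\cG^{\scn}_\cP}\to\Bun_\cG,
\]
where $\cG^{\scn}_\cP$ is the twist by $\cP$ of the corresponding parahoric model of $G^{\scn}$. These statements hold over every algebraically closed extension of $\FF$.

We claim that $\psi_\cP$ has finite fibers. By twisting, we may take $\cP$ trivial. The map $\cG^{\scn}\to\cG$ is a crossed module, so the left action of $\cG^{\scn}$ on $[\cG/\cG^{\scn}]$ is canonically trivial. It follows that the base change of $\psi_\cP$ along itself is the projection
\begin{equation}\label{eq:Z}
\Bun_{\cG^{\scn}}\times\cZ\to\Bun_{\cG^{\scn}},
\end{equation}
where $\cZ$ is the stack of sections of $[\cG/\cG^{\scn}]$ over $\overline C$.

Let $Z=\ker(G^{\scn}\to G)$. The group $\cG^{\scn}(O_x)$ is the full stabilizer of $\chi_x$, so it is the preimage of $\cG(O_x)$. Hence $\cZ(\FF)$ embeds fully faithfully in the groupoid of $Z$-torsors over $K$. After pullback to $K(Y)$, a torsor in the image extends to a torsor on $Y$ under $\ker(\widetilde\cG^{\scn}_\chi\to\widetilde\cG_\chi)$, which is a product of groups $\mu_n$. The groups $H^1_{\mathrm{fppf}}(Y,\mu_n)=\Pic(Y)[n]$, $H^1(\Sigma,Z(K(Y)))$ and $Z(K)$ are finite. So $\cZ$ has finitely many points, each with finite stabilizer, which proves the claim.

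The stack $\Bun_\cG$ is smooth and equidimensional, and the stacks $\Bun_{\cG^{\scn}_\cP}$ are smooth of a dimension independent of $\cP$. Both facts hold because $\cG$ acts trivially on the determinants of the Lie algebras. Finitely many maps $\psi_\cP$ cover $\Bun_\cG$, and they have finite fibers, so the two dimensions agree. By miracle flatness, each $\psi_\cP$ is flat and hence open. The fibers of $\kappa$ are thus open and connected, and they are the components.

By \eqref{eq:Z}, fppf locally on its image $\psi_\cP$ is a projection with fiber $\cZ$. In particular it is proper onto its image. So $R\psi_{\cP*}k$ is a local system of algebras in degree $0$, and its normalized trace splits the unit map. Therefore $\psi_\cP^*$ is injective on $H^*(\Bun^\nu_\cG)$ for $\nu=\kappa(\cP)$. The composite
\[
A\to H^*(\Bun_\cG^\nu)\to H^*(\Bun_{\cG_\cP^{\scn}})
\]
is an isomorphism by the simply connected case. Hence so is the first map.

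\subsubsection{Arbitrary parahoric models}
Take $\cI\to\cG$ as in Lemma \ref{lem:level}. Let $\cG_o$ be the special model given by special vertices $o_x$ of the alcoves. Then $\Bun_\cI$ is a bundle of full flag varieties over both $\Bun_{\cG_o}$ and $\Bun_\cG$. So the three stacks have the same components. The Leray--Hirsch theorem over $\Bun_{\cG_o}$ proves the theorem for $\cI$ with the weight $o$.

The torsors $\cP_\chi$ and $\cP_o$ differ by modifications at the points $y\in p^{-1}(\Omega)$. Each depends only on the restriction of $\cP$ to the disc at $p(y)$. By \eqref{eq:WW}, the two versions of $\alpha^z$ agree for $|z|\le1$, and differ by an element of $\sum_xR_x$ for $|z|=2$. This is a translation of the free generators of $\cT$ over $\cT_0$. So the theorem holds for $\cI$ with the weight $\chi$.

Finally, apply the Leray--Hirsch theorem over $\Bun_\cG$. It shows that the map in the theorem for $\cI$ is the base change of the map for $\cG$ along $\bigotimes_xR_x^{W_x}\to\bigotimes_xR_x$. This extension is faithfully flat, and the theorem follows. \qed

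\section{The constant term and the Artin conductor}\label{sec:conductor}

In this section we prove Theorem \ref{thm:conductor}. The model $\cG$ is special, so $\cT=A$. Write $d=d_\lambda$ and $\lambda^*=-w_0\lambda$. By Lemma \ref{lem:integral}(1), $\gamma_\lambda(1)$ is a scalar, the same on all components of $\Bun_\cG$. We show that $\gamma_\lambda(1)$ and $\gamma_{\lambda^*}(1)$ are equal, and then compute their sum.

\subsection{The opposition involution}

\begin{lemma}\label{lem:opposite}
We have $\gamma_\lambda(1)=\gamma_{\lambda^*}(1)$.
\end{lemma}

\begin{proof}
The number $|\Sigma|\gamma_\lambda(1)$ is the degree of $c^{d+1}$ on any fiber of $\rh$. Passing to the adjoint group changes this fiber by a birational morphism, so we may assume $G$ adjoint. Replacing $\chi$ by its translate under an adelic point of $G_K$ twists $\cG$ by a torsor. This does not change $\gamma_\lambda(1)$.

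Fix a pinning of $G_K$, and let $\iota$ be the pinned automorphism inducing $-w_0$. It carries $(\chi,\lambda)$ to $(\iota\chi,\lambda^*)$, and it fixes $\chi_x$ for almost all $x$. It therefore suffices to show that every special vertex is $G(K_x)$-conjugate to one fixed by $\iota$.

Move the vertex into the apartment of the pinning. It is then an intersection of walls $\mathsf w_a$, one for each simple relative root $a$, with $\mathsf w_a$ parallel to $\ker a$. If $\iota a=a$, then $\iota\mathsf w_a=\mathsf w_a$, because $\iota$ has finite order. If $\iota a\ne a$, then $2a$ is not a root. Indeed, $\iota$ preserves each simple factor, and a factor has at most one multipliable simple root. In this case the factor indexed by $a$ of the induced torus $T(K_x)$ acts transitively on the walls parallel to $\ker a$, and it preserves the walls for the other simple roots. So we can arrange that $\iota\mathsf w_a=\mathsf w_{\iota a}$ for all $a$.
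\end{proof}

\subsection{The formal adjoint}
Let $\cH'$ be the part of $\cH'_\lambda$ over one component of $\Bun_\cG$. By Theorem \ref{thm:AB}, we have two maps $\lh^*,\rh^*:A\to H^*(\cH')$. Since $\Bun_\cG$ is smooth and equidimensional, $\lh^!k=\rh^!k$. Put
\[
\sN=H^*(\cH',\lh^!k).
\]
This is the Borel--Moore homology of $\cH'$ with a shifted grading, and it is a module over $H^*(\cH')$. The pushforwards $\lh_*,\rh_*:\sN\to A$ have degree $0$. They are $A$-linear through $\lh^*$ and $\rh^*$ respectively.

Let $X_1,\dots,X_n$ be a basis of $\WW$ consisting of classes $\alpha^z$ with $\alpha\in\VV$ and $z$ homogeneous. Let $\partial_i=\partial/\partial X_i$ be the left derivatives on $A$, and put $\delta_i=\delta(X_i)$. On the space of graded linear maps $\sN\to A$, the $X_i$ and $\partial_i$ act by postcomposition. A class $b\in H^*(\cH')$ acts by $(b\phi)(m)=(-1)^{|b||\phi|}\phi(bm)$. The two actions commute in the graded sense. The operator $\Xi=\sum_i\delta_i\partial_i$ has degree $0$, commutes with $H^*(\cH')$, and satisfies $[\Xi,X_i]=\delta_i$.

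\begin{lemma}\label{lem:adjoint}
Let $\phi=\rh_*$. The sum $\phi^\dagger=\sum_{j\ge0}(-\Xi)^j\phi/j!$ is finite on each element of $\sN$, and $\phi^\dagger$ is $A$-linear through $\lh^*$.
\end{lemma}

\begin{proof}
Let $\mathfrak p\subset A$ be the ideal generated by the $X_i$ of Ran degree $0$. We first show that each $\delta_i$ is nilpotent modulo $\rh^*(\mathfrak p)H^*(\cH')$.

The cohomology of a bounded part of $\Hk_H^{\mathrm{loc}}$ is a finite graded $R^W[\hbar]$-module. So for $\alpha\in\VV$, some power of $[\alpha]_\sigma$ lies in the ideal generated by $\hbar$ and by the classes $\alpha'\in R^W_+$ of a torsor in the chain, evaluated at $\sigma y$. Work modulo the nilpotent ideal generated by $l^*H^{>0}(Y)$. Then $\hbar$ vanishes. By the K\"unneth formula and \eqref{eq:WW}, each of the other generators becomes $\rh^*(\alpha'^{\,\mathrm{pt}})\in\rh^*\mathfrak p$. The claim now follows from \eqref{eq:chain}.

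For homogeneous $m\in\sN$, the element $(\Xi^j\phi)(m)$ is a sum of terms
\begin{equation}\label{eq:terms}
\pm\,\partial_{i_1}\cdots\partial_{i_j}\,\phi(\delta_{i_1}\cdots\delta_{i_j}m).
\end{equation}
Given $N$, the element $\phi(\delta_{i_1}\cdots\delta_{i_j}m)$ lies in $\mathfrak p^N$ once $j$ is large. It vanishes if two of the indices have Ran degree $0$, since $\xi^2=0$. Derivatives in the variables of positive Ran degree preserve the powers of $\mathfrak p$. So \eqref{eq:terms} lies in $\mathfrak p^{N-1}$. It has the same cohomological degree as $m$, and so it vanishes for large $j$.

The linearity of $\phi$ says that $(X_i-\rh^*X_i)\phi=0$. Hence $(X_i-\rh^*X_i)\Xi^j\phi=-j\delta_i\Xi^{j-1}\phi$. Summing over $j$ gives $(X_i-\rh^*X_i)\phi^\dagger=\delta_i\phi^\dagger$, that is, $(X_i-\lh^*X_i)\phi^\dagger=0$.
\end{proof}

All our data descend to a finite field, so we may speak of Frobenius weights.

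\begin{lemma}\label{lem:unique}
The restrictions of $\phi^\dagger$ and $\lh_*$ to the weight $0$ part of $\sN^0$ are linearly dependent.
\end{lemma}

\begin{proof}
By \S\ref{sec:horizontal}, the map $(\lh,l)$ is a smooth base change of a map $[J\backslash M]\to\BB J$, with $M$ irreducible and proper. Since $J$ has connected fibers, every constructible sheaf on $\BB J$ is pulled back from $Y$. It follows that the sheaves $R^{-j}\lh_*\lh^!k$ are successive extensions of constant sheaves. They are constant, because $A$ vanishes in degree $1$. The Leray spectral sequence therefore reads
\[
E_2^{i,-j}=A^i\otimes H_j(M)\Longrightarrow\sN^{i-j},
\]
where $A^i$ is the part of cohomological degree $i$.

The space $A^i$ is pure of weight $i$, and $H_j(M)$ has weights $\ge-j$ by \cite{Del}. So every weight that occurs is at least the total degree. All differentials thus vanish on classes whose weight equals their total degree. Consequently the weight $-j$ part of $H_j(M)$ lifts to $\sN^{-j}$, and the weight $0$ part of $\sN^0$ is spanned by the products of these lifts with $\lh^*A^j$, for $j\ge0$.

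A degree $0$ map $\sN\to A$ that is linear through $\lh^*$ kills these products for $j>0$, because $A^{-j}=0$. The lemma follows, since $\dim H_0(M)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conductor}}
Consider the two weight $0$ classes
\[
m_1=c^{d+1}\cap[\cH'],\qquad m_2=(c^d\cup l^*\xi)\cap[\cH']
\]
in $\sN^0$. Let $\deg_\lambda>0$ be the degree of $\Gr_{H,\le\lambda}$ for $\cL_{\det}$. The opposition involution gives $\deg_{\lambda^*}=\deg_\lambda$. Exchanging the two torsors replaces $\lambda$ by $\lambda^*$ and $c$ by $-c$, so
\[
\lh_*m_1=(-1)^{d+1}|\Sigma|\,\gamma_{\lambda^*}(1),\qquad\lh_*m_2=(-1)^d\deg_\lambda.
\]

We now evaluate $\phi^\dagger$. The derivative $\partial_i$ lowers the Ran degree by that of $X_i$. By Lemma \ref{lem:integral}(2), the term \eqref{eq:terms} has Ran degree at most $2-2j$ for $m=m_1$, and at most $-2j$ for $m=m_2$. So only $j\le1$ contributes for $m_1$, and only $j=0$ for $m_2$. By Lemma \ref{lem:integral}(3), $\partial_i\phi(\delta_im_1)$ is the $i$-th diagonal entry of $-\sum_\sigma E_{\sigma\lambda}$ on $\WW$. Hence
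\begin{align*}
\phi^\dagger(m_2)&=\deg_\lambda,\\
\phi^\dagger(m_1)&=\phi(m_1)-\sum_i(-1)^{|X_i|}\partial_i\phi(\delta_im_1)
=|\Sigma|\,\gamma_\lambda(1)+\tr\Big(\sum_{\sigma\in\Sigma} E_{\sigma\lambda},\WW\Big).
\end{align*}
Lemma \ref{lem:unique} gives $\phi^\dagger(m_1)\,\lh_*m_2=\phi^\dagger(m_2)\,\lh_*m_1$, which simplifies to
\[
\gamma_\lambda(1)+\gamma_{\lambda^*}(1)=-\frac1{|\Sigma|}\tr\Big(\sum_{\sigma\in\Sigma}E_{\sigma\lambda},\WW\Big).
\]
Apply Lemma \ref{lem:opposite} and sum over the Galois orbit of $\lambda$. Since $\WW$ is dual to $H^\bullet(\overline C,j_*\VV^*)$, we obtain
\[
\Gamma_\lambda(1)=-\tfrac12\tr(\bE_\lambda,\WW)=-\tfrac12\sum_i\epsilon_{\lambda,i}\sum_{m=0}^2(-1)^m\dim H^m(\overline C,j_*\rho_i^*).
\]
By the Euler characteristic formula of Weil and Grothendieck--Ogg--Shafarevich \cite[Ch.~VI, \S4]{Ser}, the inner sum equals $-n(\rho_i)$. So $\Gamma_\lambda(1)=\bb_\lambda$. \qed

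\section{Examples}

We work out Theorem \ref{thm:same} in three cases with bad reduction.

\subsection{Iwahori level and quaternion algebras}
Let $G$ be an inner form of $\mathrm{PGL}_2$, and let $\lambda=\varpi$ be the minuscule coweight. Then $\VV=k(-2)$ and $\bE_\lambda=1$ by \cite[\S5.1]{WW}.

At an Iwahori place, take the alcove $[0,\varpi]$ and $\chi_x=u\varpi$. We have $(\varpi,\varpi)=\frac12$ and $a_{s_1}=-a_{s_0}=2\varpi$. If $\tau$ is the flip of the alcove, then $t^\varpi=s_1\tau$ and $t^{-\varpi}=s_0\tau$. One finds
\[
\partial^{(1)}_{t^\varpi}(1)=1-u,\qquad\partial^{(1)}_{t^{-\varpi}}(1)=u,\qquad\partial^{(2)}_{t^{\pm\varpi}}(1)=\mp2u(1-u)\varpi.
\]
By \eqref{eq:beta} and \eqref{eq:B}, $B_{x,\lambda}(1)=u(1-u)$ and $B_{x,\lambda}(\varpi)=-u(1-u)\varpi$. If $G$ is split at $x$, this gives
\[
Z_x(s)=q_x^{u(1-u)s}+q_x^{-1-u(1-u)s}.
\]
If $G$ is not split at $x$, then $\Frob_x$ flips the alcove. So $u=\frac12$ and the second term changes sign.

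In particular, let $\cG$ come from a maximal order in a quaternion algebra with ramification set $\mathrm{Ram}$, and let $r$ be even. The volume is
\[
2q^{\dim\Bun_\cG}(\log q)^{-r}\Big(\frac d{ds}\Big)^r\Big|_{s=0}\Big(q^{(g-1)s}\zeta_C(s+2)\prod_{x\in\mathrm{Ram}}\big(q_x^{s/4}-q_x^{-1-s/4}\big)\Big).
\]
The logarithmic derivative of the local factor at $s=0$ is $\frac14\frac{q_x+1}{q_x-1}\log q_x$. This is the term that appears for Shimura curves in \cite{KRY}.

\subsection{Ramified unitary groups}
Let $F'/F$ be a separable quadratic extension with character $\eta$; characteristic $2$ is allowed. Let $G$ be the quasi-split group $\mathrm{PU}_n$ for $F'/F$, with $n\ge3$. Let $\cG$ be special, and let $\lambda=\varpi_1$. Then $\VV=\bigoplus_{j=2}^n\eta^j(-j)$. By \cite[\S5.1]{WW} we have $E_{\varpi_1}=E_{\varpi_{n-1}}=\mathrm{id}$, so $\bE_\lambda=2$. If $r$ is even or $n$ is odd, the volume is
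\[
\gcd(2,n)\,q^{\dim\Bun_\cG}(\log q)^{-r}\Big(\frac d{ds}\Big)^r\Big|_{s=0}\ \prod_{j=2}^nq^{(2g-2+\deg\mathfrak f(\eta^j))s}L(2s+j,\eta^j).
\]

\subsection{A formula of Colmez type}
Let $C'\to C$ be a finite separable cover with function field $F'$ and arbitrary ramification. The model $\cG=\mathrm{Res}_{C'/C}\mathrm{PGL}_2$ is special. A subset $\Phi$ of $\mathrm{Hom}_F(F',F^{\mathrm{sep}})$ of size $d$ defines the coweight $\lambda=\sum_{i\in\Phi}\varpi_i$.

The space $\VV(2)$ is the permutation representation on the embeddings. Let $t_i$ be the determinant class of the $i$-th factor. We use the basis $f_i$ of $\VV$ for which $t_i^2=f_i$ on $\Gr_{\le\varpi_i}=\mathbb P^1$. Then $[f_i]=-t_i$, and $t_i^m$ integrates to $f_i^{(m-1)/2}$ for odd $m$ and to $0$ for even $m$. Expanding $t_i(\sum_{j\in\Phi}t_j)^{d+1}$ gives
\[
E_\lambda f_i=\frac{(d+1)!}6\Big(2f_i+\sum_{j\in\Phi}f_j\Big)\quad(i\in\Phi),\qquad E_\lambda f_i=0\quad(i\notin\Phi).
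\]
This determines $\bE_\lambda$, and with it the $\rho_j$ and $\epsilon_{\lambda,j}$. For $d$ even and one leg, the volume is
\[
2q^{\dim\Bun_\cG}\zeta_{C'}(2)\sum_j\epsilon_{\lambda,j}\Big(\frac{L'(2,\rho_j)}{L(2,\rho_j)\log q}+(g-1)\dim\rho_j+\frac12\deg\mathfrak f(\rho_j)\Big).
\]
Each logarithmic derivative is accompanied by half the conductor, as in \cite{Col}. A function field analogue of Colmez's formula for \'etale covers, where the conductors vanish, is proved in \cite{FYZ}.

\end{document}
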